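\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wt}{\mathsf{wt}}

\title{On Packing Arguments for Pure Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the packing argument, the standard source of lower bounds in pure differential privacy (DP), is always nearly tight. This was known for linear queries. We prove it for every statistic and every metric notion of error: if no packing rules out privacy $\eps$ with error $\alpha$, then both can be achieved up to a factor $2^{O(\sqrt{\log\Lambda})}$, where $\Lambda$ is the length of an answer. Replacing packings by fractional colorings reduces the factor to $O(\log\Lambda)$, and a logarithmic loss is unavoidable. As an application, we improve the pure-DP error for all-pairs shortest-path distances from $\widetilde O(n^{2/3})$ to $n^{1/2+o(1)}$. Our algorithms are not computationally efficient.
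\end{abstract}

\section{Introduction}\label{sec:intro}

Differential privacy (DP) \cite{DMNS06} limits what a published statistic can reveal about any one person, at some cost in accuracy. A basic goal of the theory is to determine this cost from the statistic itself. We pursue that goal for pure DP.

It is convenient to let the datasets form a metric space $(\cX,d)$.

\begin{definition}[Pure Differential Privacy]\label{def:dp}
A randomized algorithm $\cA$ on $\cX$ is \emph{$\eps$-DP} if, for all $x,x'\in\cX$ and all events $S$,
\[
\Pr[\cA(x)\in S]\le e^{\eps\cdot d(x,x')}\cdot\Pr[\cA(x')\in S].
\]
\end{definition}

When $d$ counts the steps between neighboring datasets needed to get from $x$ to $x'$, this is equivalent to the usual definition.

\paragraph*{Estimating a Statistic.}
We consider the following general task.

\begin{problem}[Private Estimation]\label{prob:est}
Given a public map $F\colon\cX\to\cY$ into a metric space $(\cY,\Delta)$, the input is a dataset $x$ and the goal is a DP estimate of $F(x)$. An algorithm $\cA$ is \emph{$(\alpha,\eta)$-accurate} if $\Pr[\Delta(\cA(x),F(x))\le\alpha]\ge1-\eta$ for every $x\in\cX$.
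\end{problem}

For example, $F$ may be any list of $k$ real-valued queries, linear or not, and $\Delta$ may be any norm. Mixed multiplicative and additive error for non-negative queries, of the kind studied in \cite{GKKMW23}, is captured by the metric $\Delta(a,b)=\max_i|\ln(a_i+\tau)-\ln(b_i+\tau)|$.

Our bounds have one size parameter, the \emph{answer length} $\Lambda\ge2$. We assume there is a finite set $\cC\subseteq\cY$ with $\ln|\cC|\le\Lambda$ such that every $F(x)$ is within $\alpha$ of a point of $\cC$. For $k$ queries with values in $\{0,\dots,N\}$ we may take $\Lambda=k\ln(N+1)$. For datasets of $n$ records from a universe $U$ we may take $\Lambda=n\ln|U|$, however many queries there are.

\paragraph*{Packings and Colorings.}
Lower bounds for pure DP are usually proved by the \emph{packing argument} \cite{HT10,BKN10}: one exhibits many datasets that are close together but have very different answers. Let $B(x,R)$ be the closed ball of radius $R$ in $\cX$.

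\begin{definition}[Packing Test]\label{def:packing}
Let $P(R,\alpha)$ be the largest size of a set of datasets that lies in a ball of radius $R$ and whose answers are pairwise more than $2\alpha$ apart. We say $F$ \emph{passes the packing test at $(\eps,\alpha)$} if $P(R,\alpha)\le\frac32e^{\eps R}$ for all $R\ge0$.
\end{definition}

A statistic that fails this test has no $\eps$-DP $(\alpha,1/3)$-accurate algorithm. Our question is the converse:
\begin{center}
\emph{If no packing rules out a private algorithm, must one exist?}
\end{center}
For linear queries and Euclidean error the answer is yes, up to polylogarithmic factors, by the work of Hardt and Talwar \cite{HT10} and Bhaskara, Dadush, Krishnaswamy, and Talwar \cite{BDKT12}. Their algorithms rely on convex geometry. Packing lower bounds also apply to nonlinear queries \cite{De12}, but to our knowledge no converse was known for general nonlinear statistics of high dimension.

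A packing is a clique in a graph of conflicts, which suggests a second test. Recall that the \emph{fractional chromatic number} of a finite graph is the least $\chi$ for which some random independent set contains each vertex with probability at least $1/\chi$.

\begin{definition}[Coloring Test]\label{def:coloring}
Let $\cX$ be finite. The \emph{conflict graph} $H(R,\alpha)$ joins $x,y\in\cX$ if $d(x,y)\le R$ and $\Delta(F(x),F(y))>2\alpha$. We say $F$ \emph{passes the coloring test at $(\eps,\alpha)$} if $H(1/(2\eps),\alpha)$ has no edges and, for all $R\ge0$, the fractional chromatic number of $H(R,\alpha)$ is at most $5e^{\eps R}$.
\end{definition}

\subsection{Our Results}\label{sec:results}

\begin{table}[ht]
\centering
\renewcommand\arraystretch{1.4}
\begin{tabular}{|l|ll|ll|}
\hline
\textbf{Test} & \multicolumn{2}{c|}{\textbf{Loss that suffices}} & \multicolumn{2}{c|}{\textbf{Loss that is needed}}\\
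\hline
Packing & $2^{O(\sqrt{\log\Lambda})}$ & : Theorem~\ref{thm:packing} & $\Omega(\log\Lambda)$ & : Theorem~\ref{thm:gap}\\
\hline
Coloring & $O(\log^2\Lambda)$ & : Theorem~\ref{thm:coloring} & $\Omega(\log\Lambda)$ & : Theorem~\ref{thm:gap}\\
\hline
\end{tabular}
\caption{Passing a test at $(\eps,\alpha)$ yields an $(a\eps)$-DP $(b\alpha,1/3)$-accurate algorithm. The entries bound the loss $ab$ for the worst statistic of answer length $\Lambda$.}
\label{tab:overview}
\end{table}

Our main result answers the question affirmatively, up to a subpolynomial factor.

\begin{theorem}[Informal; see Theorem~\ref{thm:packing}]\label{thm:packing_informal}
Every statistic that passes the packing test at $(\eps,\alpha)$ has an $(L\eps)$-DP algorithm with error $L\alpha$, where $L=2^{O(\sqrt{\log\Lambda})}=\Lambda^{o(1)}$.
\end{theorem}

Nothing else is assumed about $F$. So no other technique can prove a pure-DP lower bound that beats the best packing by polynomial factors in both parameters. Conversely, an upper bound can be proved by counting the distinct answers in a ball.

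The coloring test is also necessary for privacy (Theorem~\ref{thm:necessary}), and it gives a sharper characterization.

\begin{theorem}[Informal; see Theorem~\ref{thm:coloring}]
Every statistic that passes the coloring test at $(\eps,\alpha)$ has an $O(\eps\log\Lambda)$-DP algorithm with error $O(\alpha\log\Lambda)$.
\end{theorem}

Neither test is tight up to constants.

\begin{theorem}[Informal; see Theorem~\ref{thm:gap}]
There are statistics that pass both tests at $(3,1)$, for which an $\eps$-DP algorithm with $\eps\ge1$ and error $\alpha\ge1$ requires $\eps\alpha=\Omega(\log\Lambda)$.
\end{theorem}

Table~\ref{tab:overview} collects these bounds. We apply Theorem~\ref{thm:packing_informal} to a well-studied nonlinear statistic: the matrix of shortest-path distances in a public $n$-vertex graph with private edge weights, introduced by Sealfon \cite{Sea16}. The best pure-DP error known for it was $\widetilde O(n^{2/3}/\eps)$ \cite{GKMN22,CGK23}. The recent $n^{1/3+o(1)}/\eps$ bound of Fan, Liu, and Zou \cite{FLZ26} is for approximate DP.\footnote{The preprint arXiv:2407.06913 claimed stronger bounds. To our knowledge it was withdrawn, and it is not counted among the known bounds in \cite{FLZ26}.}

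\begin{theorem}[Informal; see Theorem~\ref{thm:apsd}]
There is an $\eps$-DP algorithm for all-pairs shortest-path distances with additive error $n^{1/2+o(1)}/\eps$, on undirected and on directed graphs.
\end{theorem}

This does not close the gap to the $\widetilde\Omega(n^{1/4})$ lower bound of \cite{BDG24}. We also stress that all our upper bounds are information-theoretic, and we make no claim about running time.

\subsection{Proof Overview}\label{sec:overview}

\paragraph*{Why a Net Is Not Enough.}
A first attempt is to run the exponential mechanism on $\cC$, scoring each $c$ by the distance from the input to a dataset for which $c$ is accurate. This works if few points of $\cC$ are accurate for the datasets in a small ball. The packing test does not imply that. Even if all answers in a ball are almost equal, they may sit at a corner where exponentially many cells of $\cC$ meet. So we must choose the rounding of $F$ to $\cC$ so that nearby datasets use \emph{exactly} the same few points. We allow randomized roundings, and we measure the number of points used by a set of datasets through a quantity that we call its \emph{weight}.

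\paragraph*{From Packings to Algorithms.}
Our argument resembles an idea of Ghazi, Kamath, Kumar, Manurangsi, and Wu \cite{GKKMW23} for private counting on trees. They classify nodes as heavy or light against a geometric sequence of thresholds and locate the \emph{transition nodes}, where the classification changes. If a tree is light for a threshold $\tau'$, it has at most $\tau'/\tau$ transition nodes for the next threshold $\tau$. The cost is thus governed by the ratio of two thresholds, and not by the size of the tree.

A similar accounting holds for roundings.

\smallskip
\textbf{Classification.}
Each dataset has a chain of growing neighborhoods, and we compare the weight of the $i$th one with a threshold $\theta^i$. The dataset moves to its transition node, the last heavy neighborhood, and borrows the output points used there. Datasets that are close, have similar answers, and make the transition at the same index all borrow from inside one slightly larger neighborhood, which is light. Their new weight is therefore at most a ratio of thresholds. The packing test bounds the number of such groups in a ball. The growth of neighborhoods is also akin to classical region growing \cite{Awe85}.

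\smallskip
\textbf{Iteration.}
We maintain a bound $e^{\rho R+\lambda}$ on the weight of every ball of radius $R$, starting from $\lambda=\Lambda$. One classification step roughly divides $\lambda$ by a parameter $K$, multiplies $\rho$ by $5$, and \emph{adds} $O(K\alpha)$ to the error. The errors add, rather than multiply, because neighborhoods are always defined by the true answers. After $\log_K\Lambda$ steps $\lambda$ is small, and the rounding can be made private.

\paragraph*{From Colorings to Algorithms.}
Here we go from small radii to large ones. At each radius we privately select an independent set of the conflict graph, keeping the input close to the intersection of all the sets selected so far. Later selections are less precise. This is harmless, because $F$ varies slowly on the sets already chosen.

\paragraph*{Lower Bounds.}
Both tests examine one radius at a time. We give a statistic whose difficulty is spread evenly over logarithmically many radii, while a private algorithm must pay for all of them at once.

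\subsection{Relation to Other General Mechanisms and Characterizations}\label{sec:related}

For queries of sensitivity one, the exponential mechanism over a net \cite{MT07,BLR13} has error $O(\alpha+\Lambda/\eps)$. This can be far from optimal: a histogram with $k$ bins and large counts has $\Lambda\ge k$, yet admits error $O(\log k/\eps)$. The inverse sensitivity mechanism \cite{AD20} and the reductions from privacy to robustness \cite{AUZ23,HKMN23} apply to general statistics, but their general guarantees also pay linearly for the dimension. Theorem~\ref{thm:packing_informal} pays only a subpolynomial factor.

Pure-DP PAC learning has been characterized by representation dimension \cite{BNS13}, by one-way communication \cite{FX14}, and by the fractional chromatic number of a \emph{contradiction graph} \cite{AMSY24}. Our conflict graphs are modeled on the last of these, with the radius as a new parameter. In \cite{AMSY24}, cliques correspond to approximate DP and fractional colorings to pure DP. For estimation, we show that the two are governed by the same notion of privacy.

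Finally, the last step of our main algorithm takes an upper envelope of exponentially discounted distributions. This device is due to Borgs, Chayes, Smith, and Zadik \cite{BCSZ18}, and an envelope was recently used for linear queries by Fitzsimons \cite{Fit26}. Our contribution is to construct distributions whose envelope remains accurate.

\subsection*{Paper Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:weights} introduces roundings and weights and relates them to privacy. The algorithms are in Section~\ref{sec:upper} and the lower bounds are in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the base-$2$ logarithm, $[n]$ for $\{1,\dots,n\}$, and $z_+$ for $\max\{z,0\}$. For $U\subseteq\cX$ let $d(x,U)=\inf_{y\in U}d(x,y)$, with $d(x,\emptyset)=\infty$.

\subsection{Packings}

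We use the packing test only through the following fact.

\begin{fact}\label{fct:classes}
Suppose $F$ passes the packing test at $(\eps,\alpha)$.
\begin{enumerate}
\item[(a)] Every ball of radius $R$ can be partitioned into at most $\frac32e^{\eps R}$ classes such that answers in the same class are within $4\alpha$ of each other.
\item[(b)] If $d(x,y)\le1/(4\eps)$, then $\Delta(F(x),F(y))\le2\alpha$.
\end{enumerate}
\end{fact}
\begin{proof}
For (a), take a maximal packing in the ball and assign each dataset to a member whose answer is within $2\alpha$ of its own. For (b), note that $P(1/(4\eps),\alpha)\le\frac32e^{1/4}<2$.
\end{proof}

\subsection{Tools from Differential Privacy}

\begin{fact}[Composition and Post-Processing]\label{fct:composition}
Running an $\eps_1$-DP algorithm and then an adaptively chosen $\eps_2$-DP algorithm is $(\eps_1+\eps_2)$-DP. Any function of the output of an $\eps$-DP algorithm is $\eps$-DP.
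\end{fact}

\begin{fact}[Laplace Mechanism, \cite{DMNS06}]\label{fct:laplace}
On $\R^m$ with the $\ell_1$ metric, adding independent Laplace noise of scale $1/\eps$ to each coordinate is $\eps$-DP. Each noise term exceeds $t/\eps$ in absolute value with probability $e^{-t}$.
\end{fact}

\begin{fact}[Exponential Mechanism, \cite{MT07}]\label{fct:em}
For each $x\in\cX$, let $u_x$ be a non-negative, nonzero function on a common finite set. If $u_x\le e^{\sigma d(x,x')}u_{x'}$ pointwise for all $x,x'$, then sampling with probability proportional to $u_x$ is $2\sigma$-DP.
\end{fact}

\section{Weight-Based Stability}\label{sec:weights}

We now define the intermediate object that our main algorithm improves step by step.

\begin{definition}[Roundings and Weights]\label{def:weight}
A \emph{rounding with error $a$} is a family $p=(p_x)_{x\in\cX}$ of distributions on $\cC$ such that $p_x(c)>0$ implies $\Delta(c,F(x))\le a$. The \emph{weight} of a nonempty set $S\subseteq\cX$ is
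\[
\wt_p(S)=\sum_{c\in\cC}\ \sup_{x\in S}p_x(c).
\]
The rounding is \emph{$(\rho,\lambda)$-stable} if $\wt_p(B(x,R))\le e^{\rho R+\lambda}$ for all $x\in\cX$ and $R\ge0$.
\end{definition}

For a deterministic rounding, $\wt_p(S)$ is the number of distinct outputs on $S$. In general it is the Shtarkov sum from universal coding \cite{Sht87}. It is monotone and subadditive in $S$, and lies between $1$ and $|\cC|$.

A stable rounding need not be private, but it can be made private cheaply when $\lambda$ is small.

\begin{lemma}[Proof in Appendix~\ref{app:to_dp}]\label{lem:to_dp}
Suppose $F$ passes the packing test at $(\eps,\alpha)$ and has a $(\rho,\lambda)$-stable rounding with error $a$. For $\eta\in(0,1)$, let $\sigma=\max\{2\rho,\ 8\eps(\lambda+\ln(5/\eta))\}$. Then there is a $2\sigma$-DP algorithm that is $(a+2\alpha,\eta)$-accurate.
\end{lemma}

\section{Upper Bounds}\label{sec:upper}

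In this section we prove that passing either test yields an algorithm, and then treat shortest paths.

\begin{theorem}[Packings]\label{thm:packing}
Suppose $F$ has answer length $\Lambda$ and passes the packing test at $(\eps,\alpha)$. Let $K\ge2$ be an integer, let $t=\lceil\log_K\Lambda\rceil$, and let $\eta\in(0,1)$. Then there is an algorithm that is
\[
O\big((5^t+\log(K/\eta))\cdot\eps\big)\text{-DP}
\qquad\text{and}\qquad
\big((16Kt+3)\cdot\alpha,\ \eta\big)\text{-accurate}.
\]
In particular, $K=2^{\lceil\sqrt{\log\Lambda}\rceil}$ gives privacy $\big(2^{O(\sqrt{\log\Lambda})}+O(\log(1/\eta))\big)\eps$ and error $2^{O(\sqrt{\log\Lambda})}\alpha$.
\end{theorem}

\begin{theorem}[Colorings]\label{thm:coloring}
Suppose $\cX$ is finite, and $F$ has answer length $\Lambda$ and passes the coloring test at $(\eps,\alpha)$. For every $\eta\in(0,1)$, there is an $O(\eps\log(\Lambda/\eta))$-DP algorithm that is $((2\lceil\log\Lambda\rceil+3)\alpha,\eta)$-accurate.
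\end{theorem}

\subsection{A Classification Step}\label{sec:classification}

The following lemma is the heart of the paper.

\begin{lemma}\label{lem:classification}
Suppose $F$ passes the packing test at $(\eps,\alpha)$. Let $p$ be a $(\rho,\lambda)$-stable rounding with error $a$, where $\rho\ge\eps$ and $\lambda>0$. For every integer $K\ge2$, there is a rounding $p'$ with error $a+16K\alpha$ that is $\big(5\rho,\ \lambda/K+\ln(6K)\big)$-stable.
\end{lemma}
\begin{proof}
Set
\[
s=\frac{\lambda}{4K\rho}\qquad\text{and}\qquad\theta=e^{4\rho s}=e^{\lambda/K}.
\]
For $x\in\cX$ and an integer $i\ge0$, define the neighborhood
\[
N_i(x)=\big\{y\in\cX:\ d(x,y)\le2si\ \text{ and }\ \Delta(F(x),F(y))\le4\alpha i\big\}.
\]
Call the pair $(x,i)$ \emph{heavy} if $\wt_p(N_i(x))\ge\theta^i$, and \emph{light} otherwise.

The pair $(x,0)$ is heavy, since $x\in N_0(x)$. If $i\ge4K$, then $\lambda=4K\rho s\le\rho si$, and stability gives
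\[
\wt_p(N_i(x))\le e^{2\rho si+\lambda}\le e^{3\rho si}<\theta^i.
\]
Hence there is a largest $i$ for which $(x,i)$ is heavy. We call it the \emph{transition index} $i(x)$; it lies in $\{0,\dots,4K-1\}$. Define
\[
p'_x(c)=\frac{\sup\{p_y(c):y\in N_{i(x)}(x)\}}{\wt_p(N_{i(x)}(x))}.
\]
By the definition of weight, $p'_x$ is a distribution on $\cC$.

We first bound the error. If $p'_x(c)>0$, then $p_y(c)>0$ for some $y\in N_{i(x)}(x)$. Therefore $\Delta(c,F(x))\le a+4\alpha\cdot i(x)\le a+16K\alpha$.

We now prove stability. Fix a ball of radius $R$ and let $j=\lfloor R/s\rfloor+1$, so that $j\ge1$ and $R\le js$. Partition the ball into the classes of Fact~\ref{fct:classes}(a), and split each class by transition index. This gives at most $4K\cdot\frac32e^{\eps R}=6Ke^{\eps R}$ nonempty groups.

Consider one group $S$, with transition index $i$, and fix $x_0\in S$. Every $x\in S$ has $d(x_0,x)\le2R\le2sj$ and $\Delta(F(x_0),F(x))\le4\alpha\le4\alpha j$. The two triangle inequalities then give
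\[
N_i(x)\subseteq N_{i+j}(x_0).
\]
Since $(x,i)$ is heavy, it follows that for all $x\in S$ and $c\in\cC$,
\[
p'_x(c)\le\theta^{-i}\cdot\sup\{p_y(c):y\in N_{i+j}(x_0)\}.
\]
On the other hand $(x_0,i+j)$ is light, because $i+j>i(x_0)$. Taking the supremum over $x\in S$ and summing over $c$, we get
\[
\wt_{p'}(S)\le\frac{\wt_p(N_{i+j}(x_0))}{\theta^i}<\frac{\theta^{i+j}}{\theta^i}=\theta^j\le\theta^{R/s+1}=e^{4\rho R+\lambda/K}.
\]
Summing over the groups and using $\eps\le\rho$, the ball has weight at most $6K\cdot e^{5\rho R+\lambda/K}$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Start with the deterministic rounding that maps each $x$ to a point of $\cC$ within $\alpha$ of $F(x)$. It has error $\alpha$. All its weights are at most $|\cC|\le e^\Lambda$, so it is $(\eps,\Lambda)$-stable.

Apply Lemma~\ref{lem:classification} $t$ times. The resulting rounding has error $(16Kt+1)\alpha$ and is $(5^t\eps,\lambda)$-stable, where
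\[
\lambda=\frac{\Lambda}{K^t}+\ln(6K)\sum_{r=0}^{t-1}K^{-r}\le1+2\ln(6K).
\]
The whole construction depends only on $F$, and not on the private input. Lemma~\ref{lem:to_dp} now gives the algorithm.
\end{proof}

One consequence is that a bound on the \emph{expected} privacy loss, linear in the distance, is almost as strong as pure DP.

\begin{corollary}\label{cor:kl}
Suppose $\cA$ is $(\alpha,1/3)$-accurate and $\mathrm{KL}(\cA(y)\,\|\,\cA(x))\le\eps\cdot d(x,y)$ for all $x,y\in\cX$. Then the conclusion of Theorem~\ref{thm:packing} holds.
\end{corollary}
\begin{proof}
Take a packing of size $P\ge2$ in $B(x,R)$. The sets of accurate outputs for its members are disjoint. So for some member $y$, this set has probability at most $1/P$ under $\cA(x)$ and at least $2/3$ under $\cA(y)$. By data processing, $\eps R$ is at least the divergence of $\mathrm{Ber}(2/3)$ from $\mathrm{Ber}(1/P)$. That divergence exceeds $0.056$ for $P=2$, and exceeds $\frac23\ln P-0.637$ for $P\ge3$. In both cases it is at least $\frac1{13}\ln P$. Thus $F$ passes the packing test at $(13\eps,\alpha)$.
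\end{proof}

\subsection{A Reduction from Estimation to Coloring}\label{sec:coloring}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Let $t=\lceil\log\Lambda\rceil$ and $R_j=2^{j-1}/\eps$ for $j\ge0$. For $j\in[t]$, let $\mu_j$ be a distribution on independent sets of $H(R_j,\alpha)$ that contains each dataset with probability at least $\frac15e^{-2^{j-1}}$. Let $\mu_{t+1}$ pick a uniform $c\in\cC$ and return the set $\{y:\Delta(F(y),c)\le\alpha\}$, labeled by $c$. Then
\begin{equation}\label{eq:coverage}
\Pr_{W\sim\mu_j}[y\in W]\ge e^{-2^{j+1}}\qquad\text{for all }y\in\cX\text{ and }j\in[t+1].
\end{equation}
Let $\sigma_j=16\eps\,(3+2^{-j}\ln(1/\eta))$. On input $x$, the algorithm proceeds as follows.
\begin{enumerate}
\item Set $U_0=\cX$.
\item For $j=1,\dots,t+1$, sample $W_j=W$ with probability proportional to $\mu_j(W)\,e^{-\sigma_jd(x,\,U_{j-1}\cap W)}$, and set $U_j=U_{j-1}\cap W_j$.
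\item Output the label of $W_{t+1}$.
\end{enumerate}
An empty intersection has probability zero, and by \eqref{eq:coverage} some intersection is nonempty. So every step is well defined.

We first bound the privacy loss. The distance from $x$ to a fixed nonempty set is $1$-Lipschitz in $x$. By Facts~\ref{fct:composition} and~\ref{fct:em}, the algorithm is DP with parameter $2\sum_j\sigma_j\le32\eps\,(3(t+1)+\ln(1/\eta))$.

For accuracy, let $y_j$ be a point of $U_j$ nearest to $x$, and let $r_j=d(x,y_j)$. Thus $y_0=x$. Applying \eqref{eq:coverage} to $y_{j-1}$, the normalizing constant in round $j$ is at least $e^{-2^{j+1}}e^{-\sigma_jr_{j-1}}$. Hence, conditioned on the earlier rounds,
\[
\Pr[r_j>r_{j-1}+R_j/8]\le e^{2^{j+1}-\sigma_jR_j/8}=\eta\,e^{-2^j}.
\]
With probability at least $1-\eta$ none of these events occurs, and then $r_j\le\sum_{i\in[j]}R_i/8\le R_j/4$ for all $j$.

Assume this, and let $0\le j\le t$. The set $U_j$ is independent in $H(R_j,\alpha)$; for $j=0$ this is because the graph has no edges. It contains both $y_j$ and $y_{j+1}$, and $d(y_j,y_{j+1})\le R_j/4+R_{j+1}/4\le R_j$. Therefore $\Delta(F(y_j),F(y_{j+1}))\le2\alpha$. Finally, the output is within $\alpha$ of $F(y_{t+1})$. The total error is at most $(2t+3)\alpha$.
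\end{proof}

\subsection{An Application to Shortest-Path Distances}\label{sec:apsd}

\begin{problem}[All-Pairs Distances, \cite{Sea16}]\label{prob:apsd}
Let $G=(V,E)$ be a public simple graph with $n\ge3$ vertices and $m$ edges, either undirected and connected or directed and strongly connected. The datasets are the weight vectors $x\in\R_{\ge0}^E$, with $d(x,x')=\|x-x'\|_1$. The statistic is the matrix $D_x$ of shortest-path distances, and $\Delta$ is the $\ell_\infty$ distance.
\end{problem}

Definition~\ref{def:dp} implies the usual requirement for this problem, which concerns only the pairs with $\|x-x'\|_1\le1$.

\begin{theorem}\label{thm:apsd}
For every $\eps>0$, there is an $\eps$-DP algorithm for Problem~\ref{prob:apsd} whose error is at most $\sqrt n\cdot2^{O(\sqrt{\log n})}/\eps$ with probability at least $1-1/n$.
\end{theorem}

The work lies in the following statement, which does not involve privacy.

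\begin{lemma}[Proof in Appendix~\ref{app:apsd}]\label{lem:apsd_packing}
There is a constant $C_0\ge1$ such that, for every $\eps>0$, Problem~\ref{prob:apsd} passes the packing test at $(\eps,\ C_0\sqrt n\log^{5/2}n/\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:apsd}]
The weights are unbounded, so we first restrict them to a box. Add Laplace noise of scale $2/\eps$ to each coordinate of the input $x$, and round to the nearest non-negative multiple of $1/\eps$. The resulting vector $\hat x$ is $(\eps/2)$-DP. Let
\[
\cX=\big\{y\in\R_{\ge0}^E:\ \|y-\hat x\|_\infty\le(2\ln(2mn)+1)/\eps\big\}.
\]
By Fact~\ref{fct:laplace} and a union bound, $x\in\cX$ with probability at least $1-1/(2n)$. Clamp $x$ coordinatewise into $\cX$. Clamping does not increase $\ell_1$ distances, so running an $(\eps/2)$-DP algorithm on the clamped input makes the whole procedure $\eps$-DP.

A grid of spacing $1/(\eps n)$ in $\cX$ has $(O(n\log n))^m$ points. Since shortest paths have fewer than $n$ edges, the distance matrices of the grid points approximate every answer to within $1/\eps$. So for any $\alpha\ge1/\eps$ the answer length on $\cX$ is $\Lambda=O(n^2\log n)$.

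Let $\eps_0=\eps/2^{c\sqrt{\log n}}$ and $\alpha=C_0\sqrt n\log^{5/2}n/\eps_0$. Restricting to $\cX$ cannot increase packing numbers, so by Lemma~\ref{lem:apsd_packing} the test is passed at $(\eps_0,\alpha)$. Apply Theorem~\ref{thm:packing} with $\eta=1/(2n)$. If the constant $c$ is large enough, the resulting algorithm is $(\eps/2)$-DP. Its error is $2^{O(\sqrt{\log n})}\alpha=\sqrt n\cdot2^{O(\sqrt{\log n})}/\eps$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We show that both tests are necessary, so that Theorems~\ref{thm:packing} and~\ref{thm:coloring} are characterizations, and that both must lose a logarithmic factor.

\begin{theorem}[Necessity]\label{thm:necessary}
If $F$ has an $\eps$-DP $(\alpha,1/3)$-accurate algorithm, then it passes the packing test at $(\eps,\alpha)$. If $\cX$ is finite, it also passes the coloring test at $(\eps,\alpha)$.
\end{theorem}

\begin{theorem}[Logarithmic Gap]\label{thm:gap}
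For every $k\ge2$, there is a statistic on a finite space, with answer length $\Lambda=k\ln(5k^2)$, that passes both tests at $(3,1)$ and has the following property. For every integer $\alpha\in[k]$, an $\eps$-DP $(\alpha,1/3)$-accurate algorithm requires $\eps\alpha\ge\ln(k/3)$.
\end{theorem}

\subsection{Necessity of the Tests}

The packing part is the standard argument of \cite{HT10,BKN10}. The coloring part is a form of correlated sampling \cite{KT02}.

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
Consider a packing in $B(x,R)$. The sets of accurate outputs for its members are disjoint, and each has probability at least $\frac23e^{-\eps R}$ on input $x$. So the packing has size at most $\frac32e^{\eps R}$.

Now let $\cX$ be finite. If the answers of $x$ and $y$ are more than $2\alpha$ apart, then $\frac23\le e^{\eps d(x,y)}\cdot\frac13$. This gives $d(x,y)\ge(\ln2)/\eps>1/(2\eps)$, so $H(1/(2\eps),\alpha)$ has no edges.

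Fix $R$. Post-process the output into the set $c\subseteq\cX$ of datasets for which it has error at most $\alpha$, and let $f_x(c)$ be the probability of $c$ on input $x$. Draw a Poisson process of unit intensity on $2^{\cX}\times[0,1]$, and define the regions
\[
O_x=\{(c,z):z\le f_x(c)\},\qquad
I_x=\{(c,z):x\in c,\ z\le e^{-\eps R}f_x(c)\}\subseteq O_x.
\]
Their measures are $|O_x|=1$ and $|I_x|\ge\frac23e^{-\eps R}$. Put $x$ in $W$ if $O_x$ contains exactly one point of the process and that point lies in $I_x$. Then $\Pr[x\in W]=|I_x|/e\ge\frac15e^{-\eps R}$.

It remains to check that $W$ is independent. Let $x,y\in W$ with $d(x,y)\le R$. Privacy gives $I_y\subseteq O_x$, so the point in $I_y$ is also the point in $I_x$. Its set $c$ contains both $x$ and $y$, and hence $\Delta(F(x),F(y))\le2\alpha$.
\end{proof}

\subsection{A Logarithmic Gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
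Let $\cX=\cY=\prod_{i=1}^k\Z_{5ki}$ and let $F$ be the identity. Writing $|\cdot|$ for cyclic distance, set
\[
d(x,y)=\max_i|x_i-y_i|\qquad\text{and}\qquad\Delta(x,y)=\max_i|x_i-y_i|/i.
\]
In words, there are $k$ cyclic counters, one person can change each by one, and the tolerance on the $i$th counter is proportional to $i$. We take $\cC=\cY$. Below we use that $\prod_{i=1}^q(z/i)=z^q/q!\le e^z$ for $z\ge0$.

\smallskip
\textsc{Packing test.}
In a ball of radius $R>0$, coordinate $i$ ranges over an arc of length at most $2R$. Cut it into $\lceil R/i\rceil$ arcs of length at most $2i$. Each resulting box contains at most one member of a packing. Therefore $P(R,1)\le\prod_{i\in[k],\,i<R}(2R/i)\le e^{2R}$.

\smallskip
\textsc{Coloring test.}
A coordinate $i\ge R/2$ cannot cause a conflict in $H(R,1)$. In particular the graph has no edges if $R\le2$. For $i<R/2$, let $q_i=\lfloor R\rfloor+2i+1\le3R$. In $\Z_{5ki}$, place $\max\{1,\lfloor5ki/q_i\rfloor\}$ arcs of $2i+1$ points each, starting at $0,q_i,2q_i,\dots$. Distinct arcs are more than $R$ apart, and the arcs cover at least a $(2i+1)/(2q_i)\ge i/(3R)$ fraction of the cycle. The datasets whose coordinates $i<R/2$ all lie in these arcs form an independent set. A uniformly random translate of it contains any given dataset with probability at least $\prod_{i\in[k],\,i<R/2}i/(3R)\ge e^{-3R}$.

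\smallskip
\textsc{Private algorithms.}
Let $f_x(c)$ be the probability of output $c$ on input $x$. Consider the integer boxes
\[
Q=\prod_{i=1}^k\{-i\alpha,\dots,i\alpha\}\qquad\text{and}\qquad Q'=\prod_{i=1}^k\{-(i+1)\alpha,\dots,(i+1)\alpha\}.
\]
Both embed in $\cX$, since $\alpha\le k$. The ratio of their sizes telescopes:
\[
\frac{|Q'|}{|Q|}=\frac{2(k+1)\alpha+1}{2\alpha+1}\ge\frac{2(k+1)}3.
\]
The uniform distributions on $Q$ and $Q'$ can be coupled to be within distance $\alpha$. Indeed, if $z$ is uniform in $[0,1)$, then $\lfloor(2b+1)z\rfloor-b$ is uniform on $\{-b,\dots,b\}$, and it changes by at most $\alpha$ when $b$ increases by $\alpha$. Privacy therefore gives, for every $c$,
\[
\frac1{|Q'|}\sum_{x\in c+Q'}f_x(c)\ \ge\ \frac{e^{-\eps\alpha}}{|Q|}\sum_{x\in c+Q}f_x(c).
\]
Sum this over $c$. The left side is at most $|\cX|/|Q'|$. By accuracy, the right side is at least $\frac23e^{-\eps\alpha}|\cX|/|Q|$. Hence $e^{\eps\alpha}\ge\frac49(k+1)\ge k/3$.
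\end{proof}

\section{Conclusions}\label{sec:conclusion}

We have shown that packings determine the trade-off between pure DP and accuracy for every statistic, up to a factor subpolynomial in the answer length. Fractional colorings determine it up to logarithmic factors.

The exact loss of the packing test remains open: it lies between $\Omega(\log\Lambda)$ and $2^{O(\sqrt{\log\Lambda})}$. A polylogarithmic bound would follow if the classification step could be made to add $O(\eps)$ to $\rho$ instead of multiplying it by a constant.

For all-pairs distances, the optimal pure-DP exponent lies between $1/4$ and $1/2$. By our characterization, finding it amounts to counting the distance matrices that arise from bounded perturbations of a weighted graph. It would also be interesting to match Theorem~\ref{thm:apsd} in polynomial time, and to find a comparable characterization for approximate DP, where packings are no longer an obstruction.

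\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:to_dp}}\label{app:to_dp}

\begin{proof}
Let $p$ be the rounding. On input $x$, output $c\in\cC$ with probability proportional to
\[
u_x(c)=\sup_{y\in\cX}\ p_y(c)\,e^{-\sigma d(x,y)}.
\]
The triangle inequality gives $u_x\le e^{\sigma d(x,x')}u_{x'}$, so the algorithm is $2\sigma$-DP by Fact~\ref{fct:em}. Since $u_x\ge p_x$, the normalizing constant is at least $1$.

Let $r=1/(4\eps)$, and call $c$ \emph{bad} if $\Delta(c,F(x))>a+2\alpha$. By Fact~\ref{fct:classes}(b), a bad $c$ has $p_y(c)=0$ for all $y\in B(x,r)$. Every other $y$ satisfies $r+j/\sigma<d(x,y)\le r+(j+1)/\sigma$ for some integer $j\ge0$. Using stability and $\rho\le\sigma/2$, we get
\begin{align*}
\sum_{c\text{ bad}}u_x(c)
&\le\sum_{j\ge0}e^{-\sigma r-j}\cdot\wt_p\big(B(x,r+(j+1)/\sigma)\big)\\
&\le\sum_{j\ge0}e^{-\sigma r-j}\cdot e^{\sigma r/2+(j+1)/2+\lambda}
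\ \le\ 5e^{\lambda-\sigma r/2}.
\end{align*}
This is at most $\eta$, because $\sigma r/2=\sigma/(8\eps)\ge\lambda+\ln(5/\eta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:apsd_packing}}\label{app:apsd}

We bound the packings in a ball $B(w,R)$ by giving a short description of $D_x$ for each $x$ in the ball. The decoder knows $w$ and $R$. The description has two parts: a weight vector $y$ whose distances are never much too small, and a few hubs that correct the distances that are too large. Inequalities between matrices are entrywise.

The hubs come from a weighted version of the hitting-set argument used in \cite{GKMN22,CGK23}.

\begin{lemma}\label{lem:hubs}
Let $\tau>0$ and let $x,y\in\R_{\ge0}^E$ satisfy $D_x\le D_y+\tau$. Let $b_v$ be the maximum of $(y_e-x_e)_+$ over the edges $e$ incident to $v$, and suppose $\sum_vb_v\le M$. Then there is a set $T\subseteq V$ with $|T|\le\lceil3M\ln n/\tau\rceil$ such that
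\[
\widehat D(s,t)=\min\Big\{D_y(s,t),\ \min_{u,v\in T}\big(D_y(s,u)+D_x(u,v)+D_y(v,t)\big)\Big\}
\]
satisfies $\|\widehat D-D_x\|_\infty\le2\tau$.
\end{lemma}
\begin{proof}
For any $T$, the assumption on $y$ and the triangle inequality give $\widehat D\ge D_x-2\tau$.

Fix a simple $x$-shortest path for each ordered pair of vertices. Call the sum of $b_v$ over a set of vertices its \emph{mass}. For each fixed path of mass at least $\tau$, consider its shortest prefix and its shortest suffix of mass at least $\tau$. This gives at most $2n^2$ vertex sets; if there are none, take $T=\emptyset$. Otherwise sample $\lceil3M\ln n/\tau\rceil$ vertices independently, with probability proportional to $b$. Each set is missed with probability at most $n^{-3}$. Since $2n^2\cdot n^{-3}<1$, some outcome $T$ meets all of them.

Consider the fixed path from $s$ to $t$. If its mass is below $\tau$, charge the excess $(y_e-x_e)_+$ of each edge to its first endpoint; this shows $D_y(s,t)\le D_x(s,t)+\tau$. Otherwise let $u$ and $v$ be the first and last vertices of $T$ on the path. The vertices strictly before $u$ have mass below $\tau$, so the same charging gives $D_y(s,u)\le D_x(s,u)+\tau$. Charging to last endpoints gives $D_y(v,t)\le D_x(v,t)+\tau$. In both cases $\widehat D(s,t)\le D_x(s,t)+2\tau$.
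\end{proof}

For small radii we find $y$ by multiplicative updates, in the style of \cite{Lit88,HR10}. Each update is made along a shortest path of the current $y$. The decoder can compute that path from its two endpoints, so an update costs only $O(\log n)$ bits.

\begin{lemma}\label{lem:dominate}
Let $R,\tau>0$ and let $x,w\in\R_{\ge0}^E$ satisfy $\|x-w\|_1\le R$. There is $y\in\R_{\ge0}^E$ with $D_x\le D_y+\tau$ and $\|y-x\|_1\le R(2\log m+5)$ that is determined by $w$, $R$, and a list of at most $R(\log m+1)/\tau$ pairs of vertices.
\end{lemma}
\begin{proof}
Maintain a vector $z$, initially $z_e=R/m$ for all $e$, and let $y=w+2z$. While some pair has $D_x(s,t)>D_y(s,t)+\tau$, append it to the list and double $z_e$ on every edge of the lexicographically first simple $y$-shortest path $\pi$ from $s$ to $t$. The list determines the final $y$.

Let $a_e=(x_e-w_e)_+$, so that $\|a\|_1\le R$. Write $a(\pi)$ for the sum of $a$ over $\pi$, and similarly for other vectors. Just before an update,
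\[
w(\pi)+a(\pi)\ge x(\pi)\ge D_x(s,t)>w(\pi)+2z(\pi)+\tau,
\]
so $a(\pi)>2z(\pi)+\tau$. Consider the potential
\[
\Phi=\sum_{e\in E}\Big(a_e\log\frac{mz_e}R-z_e\Big).
\]
It starts at $-R$, and an update increases it by $a(\pi)-z(\pi)>z(\pi)+\tau$. On the other hand $\Phi\le R\log m$ at all times, because for $a_e>0$ we have
\[
a_e\log\frac{mz_e}R=a_e\log\frac{z_e}{a_e}+a_e\log\frac{ma_e}R\le z_e+a_e\log m.
\]
So the sum of $z(\pi)+\tau$ over all updates is at most $R(\log m+1)$. This bounds the length of the list. An update increases $\|z\|_1$ by $z(\pi)$, so it also gives $\|z\|_1\le R(\log m+2)$. Finally, $\|y-x\|_1\le R+2\|z\|_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apsd_packing}]
Distances scale linearly with the weights, so $P(R,\alpha/\eps)=P(\eps R,\alpha)$, and we may assume $\eps=1$. Let $\tau=C\sqrt n\log^{5/2}n$ for a large constant $C$. The constants hidden below do not depend on $C$.

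Fix a ball $B(w,R)$. We encode each $x$ in it by a string of $\lfloor R\rfloor$ bits from which $D_x$ can be recovered to within $3\tau$. Two vectors with the same encoding have answers within $6\tau$ of each other. Hence $P(R,3\tau)\le2^R$, which proves the lemma with $C_0=3C$. Note that $\|D_x-D_w\|_\infty\le\|x-w\|_1\le R$.

\begin{itemize}
\item \textsc{Case $R\le\tau$.} The decoder outputs $D_w$.

\item \textsc{Case $\tau<R\le n$.} Take $y$ from Lemma~\ref{lem:dominate}, and let $h=R\log^2n/\tau\ge1$. The list that determines $y$ takes $O(h)$ bits. Apply Lemma~\ref{lem:hubs} with $M=2R(2\log m+5)$, which is valid because $\sum_vb_v\le2\|y-x\|_1$. This gives $|T|=O(h)$.

Write down $T$ and, for all $u,v\in T$, the nearest integer to $D_x(u,v)-D_w(u,v)\in[-n,n]$. From these the decoder computes $\widehat D$ to within $1$, and so $D_x$ to within $3\tau$. The number of bits is
\[
O(h^2\log n)=O\Big(\frac{R^2\log^5n}{\tau^2}\Big)=O\Big(\frac{R^2}{C^2n}\Big)=O(R/C^2).
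\]

\item \textsc{Case $R>\max\{n,\tau\}$.} Let $\kappa=2\log(2m+1)$. Let $j_e$ be $(x_e-w_e)/\kappa$ rounded toward zero, and set $y_e=w_e+\kappa(j_e+1)$. Then $x_e\le y_e\le x_e+2\kappa$. The integer vector $j$ has $\|j\|_1\le R/\kappa$, so there are at most $(2m+1)^{R/\kappa}=2^{R/2}$ possibilities for $y$.

Apply Lemma~\ref{lem:hubs} with $M=2\kappa n$, which gives $|T|=O(1+n\log^2n/\tau)$. Write down $T$ and, for all $u,v\in T$, the nearest integer to $D_y(u,v)-D_x(u,v)\in[0,2\kappa n]$. The decoder again recovers $D_x$ to within $3\tau$. The number of bits is
\[
\frac R2+O\Big(\log n+\frac{n^2\log^5n}{\tau^2}\Big)=\frac R2+O\Big(\frac\tau C+\frac n{C^2}\Big)=\frac R2+O(R/C).
\]
\end{itemize}
For $C$ large enough, the encoding fits in $\lfloor R\rfloor$ bits in every case.
\end{proof}

\end{document}
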